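# Clustering with outliers: constant approximation for every symmetric norm

Claude

*Autonomous unpublished manuscript*

## Abstract

Minimum-norm $k$-clustering generalizes $k$-median, $k$-means and $k$-center, and Chakrabarty and Swamy (STOC 2019) gave a constant approximation for it. When a prescribed number of points may be discarded as outliers, a constant approximation is known for ordered norms (Deng and Zhang, APPROX 2022). For general norms this yields only a factor of $O(\log n)$. In this paper, we give a randomized polynomial-time constant approximation for clustering with outliers under every monotone symmetric norm. It uses no extra centers and no extra outliers, and it solves no linear program.

## 1 Introduction

Clustering with outliers asks for a few centers that serve most of a dataset well. We are given a set $P$ of $n$ clients and a set $F$ of facilities in a metric space with distance $d$, and positive integers $k$ and $m\le n$. For a nonempty set $S\subseteq F$, let $v(S)\in\mathbb R^m$ consist of the $m$ smallest of the distances $d(p,S)$, $p\in P$. The other $n-m$ clients are the outliers. The task is to find a set $S$ of at most $k$ facilities minimizing

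$$f(v(S)),$$

where $f$ is a norm given by a value oracle. We assume that $f$ is *monotone* ($0\le x\le y$ implies $f(x)\le f(y)$) and *symmetric* (invariant under permuting coordinates). The norms $\ell_1$, $\ell_2$ and $\ell_\infty$ give $k$-median, the square root of $k$-means, and $k$-center with outliers.

The problem is NP-hard to approximate within a factor below 2, already for $k$-center (Hsu and Nemhauser, 1979). On the positive side, constant approximations with outliers were found one objective at a time. Charikar et al. (2001) treated $k$-center, Chen (2008) treated $k$-median, and Krishnaswamy et al. (2018) improved the ratio for $k$-median and added $k$-means. Without outliers, Chakrabarty and Swamy (2019) handled all monotone symmetric norms at once, with ratio $408+\varepsilon$.

The closest result to ours is by Deng and Zhang (2022). They gave a 127-approximation with outliers for *ordered* norms. These are the nonnegative combinations of the norms $\mathrm{Top}_\ell$, where $\mathrm{Top}_\ell(x)$ sums the $\ell$ largest entries of $x$ in absolute value. Every monotone symmetric norm is within a factor $O(\log n)$ of an efficiently computable ordered norm (Patton et al., 2023), so their result implies an $O(\log n)$-approximation in general. To our knowledge this is the best published ratio in polynomial time, and whether a constant is possible has remained open.

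### 1.1 Our contribution

We show that a constant is possible. In fact, one list of solutions, computed without access to $f$, is good for every norm.

**Theorem 1 (Main theorem).** *There is a randomized polynomial-time algorithm that outputs a list of nonempty sets of at most $k$ facilities such that, with probability at least $1-2^{-n}$, the following holds. For every nonempty $S^*\subseteq F$ with $|S^*|\le k$, some set $S$ in the list satisfies*

$$f(v(S))\le 10^{12}\cdot f(v(S^*))$$

*for all monotone symmetric norms $f$.*

Evaluating $f$ on the list therefore gives a constant approximation. A maximum of ordered norms is a monotone symmetric norm, so the theorem also covers min-max ordered $k$-median with outliers. We have not tried to optimize the constant.

### 1.2 Related Work

Constant approximations for ordered $k$-median without outliers are due to Byrka et al. (2018) and Chakrabarty and Swamy (2018). For general norms, Pulyassary and Swamy (2026) gave a fast algorithm that opens $O(k)$ centers, and Dai et al. (2026) studied algorithms parameterized by $k$. For sum objectives with outliers, see also Gupta et al. (2021) and the recent preprint arXiv:2612.26117.

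An ordered norm can be replaced by a single sum of proxy costs, whereas a general norm leads to logarithmically many simultaneous budgets. This reduction appears in Chakrabarty and Swamy (2019) and is stated in general by Chen et al. (2025). The latter also treat minimum-norm paths by approximate dynamic programming, which gives a constant ratio in time $n^{O(\log\log n)}$.

We use several known ideas:

- Choosing well-separated dense balls goes back to Charikar et al. (2001) and Mettu and Plaxton (2003).
- Closing one color class of a forest of nearby centers is from Charikar et al. (2002).
- Lemma 8 uses heavy paths (Sleator and Tarjan, 1983).
- Lemma 9 is a version of the round-or-cut argument of Chakrabarty and Negahbani (2018), with the filtering of Chakrabarty et al. (2016). We replace the ellipsoid method by the perceptron (Novikoff, 1962).
- Multiplicative potentials for inputs in random order are common in online packing (Agrawal and Devanur, 2015; Gupta and Molinaro, 2016).

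### 1.3 Our method, in a nutshell

Let $\Delta$ be the largest distance paid by an optimal solution. We consider $L=O(\log n)$ distance scales below $\Delta$, and guess for each a budget on the number of served clients that may be farther away than that scale. The budgets may be exceeded by a constant factor, but $k$ and $m$ must be respected exactly.

The main step replaces the metric by a hierarchy of partitions. A random tree embedding (Fakcharoenphol et al., 2003) would lose a logarithmic factor. Our hierarchy instead depends on one guessed density threshold per scale. We move the optimal centers into it scale by scale: we close cheap centers that have a close neighbor, and reopen them in dense cells that lack a center. Every loss is charged to nearby clients that the optimum leaves far away. Outliers do not disturb this charging, because the optimum serves *every* client at distance less than $\Delta$.

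The top cells of the hierarchy can then be treated independently. It remains to pick one option per cell subject to $L$ budgets. Tracking all budgets accurately would take superpolynomial time. We process the cells in random order and track a budget more accurately only when its small contributions accumulate unusually fast. A potential argument shows that $O(L)$ bits of state suffice in total.

Section 2 sets up the scales and budgets. Section 3 gives the analysis, with some proofs postponed to Appendix A.

## 2 Preliminaries

Distances are rational, and distinct points may be at distance zero. We write $B(x,r)=\{p\in P:d(p,x)\le r\}$ and $[L]=\{1,\dots,L\}$. The distance to a set is the distance to its nearest point. Vectors are compared coordinatewise, and ties are broken by a fixed rule. We may assume $k\le n$.

The following classical fact lets us ignore $f$.

**Lemma 2** (Hardy et al., 1934; see Chakrabarty and Swamy, 2019). *If $x,y\in\mathbb R^m_{\ge0}$ satisfy $\mathrm{Top}_\ell(x)\le\alpha\,\mathrm{Top}_\ell(y)$ for all $\ell\in[m]$, then $f(x)\le\alpha f(y)$ for every monotone symmetric norm $f$.*

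Fix a solution $S^*$. Let $A$ be a set of $m$ clients nearest to $S^*$, which we call *served*, and let $\Delta$ be the largest entry of $v(S^*)$. Every client with $d(p,S^*)<\Delta$ is served. We assume $\Delta>0$ until Appendix A.4.

We delete all clients with $d(p,F)>\Delta$, none of which is served. From now on, $P$ denotes the remaining clients, so $|P|\le n$.

Let $\Lambda=2000$, let $L$ be the least positive integer with $\Lambda^L\ge n$, and put

$$r_i=\Lambda^{i-L-1}\Delta .$$

Thus $r_1\le\Delta/n$, $r_{L+1}=\Delta$ and $2^L\le 2n$.

For $i\in[L]$, a served client is *$i$-costly* if $d(p,S^*)>r_i$. Let $u_i\ge1$ be the number of $i$-costly clients. The *budget* $b_i$ is the least power of two that is at least $\sum_{h=i}^L2^{h-i}u_h$. With $b_{L+1}=0$, we have

$$u_i\le b_i<4n^2,\qquad b_i\ge 2b_{i+1},\qquad \sum_{h>i}b_h\le b_i. \tag{1}$$

All sequences that the algorithm guesses come from the following small family.

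**Definition 3 (Legal sequences).** A sequence of length $L$ is *legal* if it is nonincreasing and each entry is either zero or a power of two between $1$ and $8n^2$.

There are at most $2^{L+2\log_2n+5}=O(n^3)$ legal sequences, and $b=(b_1,\dots,b_L)$ is one of them. Every nonincreasing integer vector $a\in[0,2n]^L$ has a *legal rounding* $e$ with $a\le e\le2a$.

Next, we show that it is enough to meet the budgets approximately.

**Lemma 4.** *Let $\gamma\ge1$ and $S\subseteq F$. Suppose that at least $m$ clients are within $r_{L+2}$ of $S$ and, for each $i\in[L]$, at least $m-\gamma b_i$ clients are within $r_{i+1}$ of $S$. Then $f(v(S))\le3\gamma\Lambda^2f(v(S^*))$ for every monotone symmetric norm $f$.*

*Proof.* Fix $\ell\in[m]$. Every entry $x$ of $v(S)$ satisfies $x\le r_2+\sum_{i\in[L]}r_{i+2}\mathbf 1[x>r_{i+1}]$, and at most $\gamma b_i$ entries exceed $r_{i+1}$. Hence

$$
\begin{aligned}
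\mathrm{Top}_\ell(v(S))&\le \ell r_2+\Lambda^2\sum_{i\in[L]}r_i\min\{\ell,\gamma b_i\}\\
&\le\Lambda\Delta+2\gamma\Lambda^2\sum_{i\in[L]}r_i\sum_{h=i}^L2^{h-i}\min\{\ell,u_h\}\\
&\le\Lambda\Delta+\frac{2\gamma\Lambda^2}{1-2/\Lambda}\sum_{h\in[L]}r_h\min\{\ell,u_h\}.
\end{aligned}
$$

On the other hand, $\mathrm{Top}_\ell(v(S^*))$ is at least $\Delta$ and at least $\sum_{h\in[L]}(r_h-r_{h-1})\min\{\ell,u_h\}$. Since $r_h-r_{h-1}=(1-1/\Lambda)r_h$, the claim follows from Lemma 2. ∎

## 3 Analysis

We first build the hierarchy and show that it contains a good solution. Then we describe such solutions by independent choices and show how to make these choices. Centers are placed on clients and moved to facilities only at the end.

### 3.1 Structural analysis

The hierarchy is built by repeated use of one merging routine. We call the parts of a partition *cells*.

> **Algorithm 1:** $\mathrm{Gather}(\mathcal Q,X,s)$
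>
> **Input:** a partition $\mathcal Q$ of $P$ into cells of diameter at most $s$, and a set $X\subseteq P$
>
> 1. Choose a maximal set $Z\subseteq X$ with pairwise distances greater than $3s$. Its points are the *hubs*.
> 2. Assign each cell within distance $4s$ of $Z$ to a nearest hub.
> 3. Merge the cells assigned to each hub, and leave the other cells unchanged.

**Lemma 5.** *After Algorithm 1, the cell of a hub $z$ contains $B(z,s)$ and is contained in $B(z,5s)$. All cells have diameter at most $10s$. Every client within $s$ of $X$ lies in the cell of a hub.*

*Proof.* An old cell meeting $B(z,s)$ lies in $B(z,2s)$. It is therefore more than $s$ away from every other hub and is assigned to $z$. Every old cell assigned to $z$ lies in $B(z,5s)$, which gives the diameter bound. By maximality of $Z$, a client within $s$ of $X$ is within $4s$ of $Z$. ∎

Let $\theta$ be a legal sequence with positive entries. Put $\rho_i=3r_i$ and $w_i(x)=|B(x,\rho_i)|$. At level $i$, a client $x$ is

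- *dense* if $w_i(x)\ge\theta_i$;
- *dominant* if $|B(x,10\rho_i)|<2w_i(x)$.

> **Algorithm 2:** The hierarchy for $\theta$
>
> 1. Let $\mathcal Q_0$ be the partition of $P$ into singletons.
> 2. For $i=1,\dots,L$:
>    - $\mathcal Q_i'=\mathrm{Gather}(\mathcal Q_{i-1},\{\text{dominant clients}\},3\rho_i)$
>    - $\mathcal Q_i=\mathrm{Gather}(\mathcal Q_i',\{\text{dense clients}\},30\rho_i)$

The *level-$i$ cells* are those of $\mathcal Q_i$, and the *level-$i$ hubs* are the hubs of the second call. By induction and Lemma 5, both calls are valid and level-$i$ cells have diameter at most $300\rho_i=900r_i<r_{i+1}$. We call level-$L$ cells *top cells*.

The purpose of the first call is to keep dominant balls whole.

**Lemma 6.** *If $x$ is dominant at level $i$, then $B(x,\rho_i)$ lies in one level-$i$ cell.*

*Proof.* The first call has a dominant hub $z$ with $d(x,z)\le9\rho_i$. Both $B(x,\rho_i)$ and $B(z,\rho_i)$ lie in $B(x,10\rho_i)\cap B(z,10\rho_i)$. If they were disjoint, we would get $w_i(x)+w_i(z)<2\min\{w_i(x),w_i(z)\}$, which is impossible. So $d(x,z)\le2\rho_i$, and $B(x,\rho_i)\subseteq B(z,3\rho_i)$. By Lemma 5, the latter ball lies in one cell of $\mathcal Q_i'$. ∎

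For $o\in S^*$, let $t_o$ be a client nearest to $o$. We call $o$ *inner* if $d(o,t_o)\le r_L$, and we let $k_0$ be the number of inner facilities. The next lemma is our main structural result.

**Lemma 7.** *There are a legal sequence $\theta$ with positive entries and a set $T\subseteq P$ such that, in the hierarchy for $\theta$:*

*(a) $|T|\le k_0$;*

*(b) for each $i\in[L]$, all but at most $14b_i$ served clients lie in level-$i$ cells that meet $T$;*

*(c) every top cell that meets $T$ consists of served clients;*

*(d) $d(t_o,T)\le\Delta$ for every inner $o$.*

*Proof.* Start with $T_0=\{t_o:o\text{ inner}\}$ and $\theta_0=2b_1$. We construct $\theta_i$ and $T_i\subseteq P$ for $i=1,\dots,L$, and call the elements of these sets *tokens*. We maintain three invariants, which hold for $i=0$:

- (I) $d(t_o,T_i)\le r_{i+1}$ for every inner $o$.
- (II) $d(t,S^*)\le r_L+453\sum_{h=1}^ir_h$ for every $t\in T_i$.
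- (III) $|T_i|+2\lfloor b_{i+1}/\theta_i\rfloor\le k_0$.

The bound in (II) is at most $455r_L$, and $\Delta=2000r_L$. Hence

$$\text{every client within }1500r_L\text{ of a token is served.}\tag{2}$$

Consider level $i$, and write $\rho=\rho_i$ and $w=w_i$. If $d(p,o)\le r_i$ for a client $p$ and some $o\in S^*$, then $o$ is inner and $d(p,t_o)\le2r_i$. By (I), $d(p,T_{i-1})\le\rho$. Therefore

$$\text{every served client with }d(p,T_{i-1})>\rho\text{ is $i$-costly.}\tag{3}$$

**Choosing the threshold.** A token of $T_{i-1}$ is *crowded* if another token of $T_{i-1}$ is within $20\rho$ of it, and *isolated* otherwise. Let $W(x)$ be the sum of $w(t)$ over the crowded tokens with $w(t)<x$. Let $\theta_i$ be the largest power of two with

$$\theta_i\le\theta_{i-1}\quad\text{and}\quad W(\theta_i)\le8b_i.$$

It exists because $W(1)=0$. This choice determines $\mathcal Q_i$. Put $q=\lfloor b_i/\theta_i\rfloor$.

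**Removing tokens.** We find a set $R_i$ of crowded tokens such that

$$|T_{i-1}\setminus R_i|+2q\le k_0,\qquad\sum_{t\in R_i}w(t)\le4b_i,\tag{4}$$

and every token of $R_i$ is within $20\rho$ of $T_{i-1}\setminus R_i$.

If $\theta_i=\theta_{i-1}$, then $R_i=\emptyset$ works by (III). Otherwise $W(2\theta_i)>8b_i$, so more than $4q$ crowded tokens have $w(t)<2\theta_i$. Join two crowded tokens if they are within $20\rho$ of each other, and properly two-color a spanning forest of this graph. Every crowded token has a neighbor of the other color. Let $R_i$ consist of $2q$ tokens of one color with $w(t)<2\theta_i$. Then (4) follows from $|T_{i-1}|\le k_0$ and $2q\cdot2\theta_i\le4b_i$.

**Adding tokens.** Call a level-$i$ hub $z$ *needy* if $d(z,T_{i-1})\le151\rho$ and its cell contains no token of $T_{i-1}\setminus R_i$. Let $T_i$ consist of $T_{i-1}\setminus R_i$ and all needy hubs.

Let $z$ be needy. If a client of $B(z,\rho)$ were within $\rho$ of $T_{i-1}$, then a token of $T_{i-1}\setminus R_i$ would be within $22\rho$ of $z$. By Lemma 5, it would lie in the cell of $z$, a contradiction. So, by (2) and (3), all clients of $B(z,\rho)$ are $i$-costly.

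These balls are disjoint for different hubs, and each contains at least $\theta_i$ clients. Hence there are at most $\lfloor u_i/\theta_i\rfloor\le q$ needy hubs. By (4), $|T_i|+q\le k_0$, and (III) follows from $b_i\ge2b_{i+1}$. Invariant (I) holds because $r_i+20\rho\le r_{i+1}$, and (II) holds because $151\rho=453r_i$.

**The loss at level $i$.** We count the served clients $p$ whose level-$i$ cell avoids $T_i$. By (3), at most $u_i$ of them are farther than $\rho$ from $T_{i-1}$. Each of the others lies in $B(t,\rho)$ for some $t\in T_{i-1}$. There are four cases.

1. *The token $t$ is dense.* By Lemma 5, $p$ lies in the cell of a hub $z$, and $d(z,t)\le151\rho$. This cell meets $T_i$ by construction, so the case does not occur.
2. *The token $t$ is crowded and not dense.* This accounts for at most $W(\theta_i)\le8b_i$ clients.
3. *The token $t$ is isolated and dominant.* Then $t\in T_i$, and $p$ is in the cell of $t$ by Lemma 6. This case does not occur either.
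4. *The token $t$ is isolated and not dominant.* The annulus $B(t,10\rho)\setminus B(t,\rho)$ contains at least $w(t)$ clients. They are all farther than $\rho$ from $T_{i-1}$, so they are $i$-costly by (2) and (3). The annuli of different isolated tokens are disjoint. This accounts for at most $u_i$ clients.

In total, the loss is at most $2u_i+8b_i\le10b_i$.

**Conclusion.** Let $T=T_L$. The sequence $\theta$ is legal since $\theta_0<8n^2$. Properties (a), (c) and (d) follow from (III), (2) and (I), respectively.

For (b), consider a level-$i$ cell that meets $T_i$ but not $T$. It contains a token $t\in R_h$ for some $h>i$. Its diameter is at most $r_{i+1}\le\rho_h$, so it lies in $B(t,\rho_h)$. By (4) and (1), such cells contain at most $\sum_{h>i}4b_h\le4b_i$ clients altogether. Adding the loss of $10b_i$ gives (b). ∎

### 3.2 From the hierarchy to plans

Fix $\theta$ and $T$ as in Lemma 7. For a top cell $Q$, a nonempty set $X\subseteq Q$ and $i\in[L]$, define

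$$
\begin{aligned}
\mathrm{miss}_i(Q,X)&=\#\{p\in Q:\text{the level-$i$ cell of $p$ avoids }X\},\\
\mathrm{load}_i(Q,X)&=\mathrm{miss}_i(Q,X)+\#\{p\in Q:d(p,F)>r_i\}.
\end{aligned}
$$

Both quantities are nonincreasing in $i$. The next lemma, proved in Appendix A.2, says that a top cell has few relevant sets of centers.

**Lemma 8.** *For each top cell $Q$, we can compute in polynomial time a list $\mathcal S(Q)$ of nonempty subsets of $Q$ with the following property. For every nonempty $X\subseteq Q$, some $X'\in\mathcal S(Q)$ satisfies $|X'|\le|X|$ and*

$$\mathrm{miss}_i(Q,X')\le2\sum_{h=i}^L\mathrm{miss}_h(Q,X)\qquad\text{for all }i\in[L].$$

Lemma 7 accounts for only $m-14b_L$ clients. To serve all $m$, we need one more structure, at scale $\Delta$.

An *anchor system* consists of a set $Z\subseteq P$ of *anchors* with pairwise distances greater than $7\Delta$, and a partition $(P_z)_{z\in Z}$ of $P$ with $z\in P_z\subseteq B(z,7\Delta)$. The following is proved in Appendix A.3.

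**Lemma 9.** *Given $P$ and $\Delta$, we can compute $n^3+1$ anchor systems in polynomial time, one of which satisfies $\sum_{z\in Z\cap A}|P_z|\ge m$.*

Fix such a system. Assign each top cell to a nearest anchor, and call the set of cells assigned to $z$ the *district* of $z$. Top cells have diameter at most $\Delta$. Consequently:

- Every cell in the district of $z$ lies in $B(z,8\Delta)$.
- Every top cell that meets $B(z,3\Delta)$ is in the district of $z$, since it is more than $3\Delta$ away from the other anchors.

**Definition 10 (Plans).** A *plan* selects some top cells, a set $X_Q\in\mathcal S(Q)$ for each selected cell $Q$, and some anchors whose districts contain no selected cell. Its *centers* are the points of the sets $X_Q$ and the selected anchors. An anchor is *active* if it is selected or its district contains a selected cell.

The *load* of the plan is the vector $\sum_Q\mathrm{load}(Q,X_Q)$. Its *label* is $(\kappa,\mu,\nu)$, where

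$$\kappa=\text{number of centers},\qquad\mu=\sum_{Q\text{ selected}}|Q|,\qquad\nu=\sum_{z\text{ active}}|P_z|.$$

A label is *admissible* if $\kappa\le k$, $\mu\ge m-14b_L$ and $\nu\ge m$.

We now show that a good plan exists and that every good plan gives a good solution.

**Lemma 11.** *Some plan has an admissible label and load at most $57b$.*

*Proof.* Select the top cells $Q$ that meet $T$, and obtain $X_Q$ by applying Lemma 8 to $T\cap Q$. Also select each served anchor whose district contains no selected cell.

All served anchors are active, so $\nu\ge m$. Lemma 7(b) with $i=L$ gives $\mu\ge m-14b_L$.

Each served anchor $z$ has a facility $o\in S^*$ within $\Delta$, and different anchors have different such facilities. We have $d(z,t_o)\le2\Delta$. If $o$ is inner, then $d(z,T)\le3\Delta$ by Lemma 7(d), so the district of $z$ contains a selected cell. Hence at most $|S^*|-k_0$ anchors are selected. Lemma 7(a) now gives $\kappa\le k$.

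By Lemma 7(c), the selected cells contain only served clients. So Lemma 7(b) gives $\sum_Q\mathrm{miss}_h(Q,T\cap Q)\le14b_h$ for each $h$. By Lemma 8 and (1), $\sum_Q\mathrm{miss}_i(Q,X_Q)\le56b_i$. Finally, a served client with $d(p,F)>r_i$ is $i$-costly, so these clients add at most $b_i$ to the load. ∎

**Lemma 12.** *Suppose a plan has an admissible label and load at most $\gamma b$. Move each of its centers to a nearest facility. The resulting set $S$ has size at most $k$ and satisfies the hypothesis of Lemma 4 with $\gamma+14$ in place of $\gamma$.*

*Proof.* For every client $p$ and center $c$, the triangle inequality gives

$$d(p,S)\le d(p,c)+d(c,F)\le2d(p,c)+d(p,F).$$

If $z$ is active, then every $p\in P_z$ has a center within $15\Delta$. Since $d(p,F)\le\Delta$, at least $\nu\ge m$ clients are within $31\Delta\le r_{L+2}$ of $S$.

Among the $\mu$ clients of the selected cells, all but at most $\gamma b_i$ have a center within $900r_i$ and a facility within $r_i$. They are within $1801r_i\le r_{i+1}$ of $S$, and there are at least $m-(\gamma+14)b_i$ of them. ∎

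### 3.3 Finding a good plan

Consider the following selection problem. There are $N$ groups, each with an explicit list of options. An option has a load in $\mathbb Q_{\ge0}^L$ and a label in $\mathbb Z_{\ge0}^3$. A *choice* takes one option from each group, and its load and label are the corresponding sums.

**Lemma 13.** *There is a randomized algorithm $\mathrm{Select}$ that takes the groups, a budget $\beta\in\mathbb Q_{\ge0}^L$ and a target $\lambda\in\{0,\dots,n\}^3$, and runs in time $2^{O(L)}$ times a polynomial in $n$ and the input size. It either fails or returns a choice with label $\lambda$ and load at most $15\beta$. If some choice has label $\lambda$ and load at most $\beta$, it succeeds with probability at least $1/2$.*

*Proof.* Delete the options that exceed $\beta$ in some coordinate. Ignore the coordinates with $\beta_j=0$, and scale the others so that $\beta_j=1$. We keep writing $L$ for the number of coordinates. Make $N$ even by adding, if necessary, a group whose only option is zero.

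Order the groups uniformly at random. We process the two halves of the order separately, in the same way. Let $g_1,\dots,g_{N/2}$ be one half.

**The dynamic program.** A *record* at time $t$ is a choice for $g_1,\dots,g_t$, together with three numbers for each coordinate $j$:

- a precision $\sigma_j$, initially $0$;
- a counter $c_j$ for large entries, initially $0$;
- a weight $\pi_j$ for small entries, initially $1$.

To extend a record by an option with load $a$, do the following for each $j$, with $\eta=2^{\sigma_j}$.

1. If $a_j\ge1/\eta$, call $a_j$ *large*, add $\lfloor\eta a_j\rfloor/\eta$ to $c_j$, and put $y=0$. Otherwise call $a_j$ *small* and put $y=\eta a_j$.
2. Multiply $\pi_j$ by $(1+y)/(1+2\eta/N)$.
3. If now $\pi_j\ge2$, increase $\sigma_j$ by one and reset $\pi_j$ to $1$.

The *potential* of a record is $\Phi=\sum_j(\sigma_j+\pi_j)$. Its *signature* consists of its label, $\sigma$ and $c$.

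At time $t$, extend every stored record by every option of $g_t$. Discard a new record if $\Phi>4L$, if some $c_j>1$, or if its label exceeds $\lambda$ in some coordinate. For each remaining signature, store one record of least potential. At the end, combine one final record from each half whose labels sum to $\lambda$. If there is no such pair, fail.

**Running time.** A stored record has $\sum_j\sigma_j\le4L$, which leaves at most $\binom{5L}{L}\le2^{5L}$ vectors $\sigma$. Each $c_j$ is a multiple of $2^{-\sigma_j}$ in $[0,1]$, so for each $\sigma$ there are at most $2^{5L}$ vectors $c$. Thus at most $2^{10L}(n+1)^3$ records are stored at any time. All numbers are rationals of polynomial length.

**Every final record has small load.** Fix a coordinate $j$. The large entries sum to at most $2c_j\le2$.

For the small entries, consider the $\tau$ consecutive extensions that use a given value of $\eta$. During them, $\pi_j$ starts at $1$ and stays below $4$. Since $2^y\le1+y$ for $y\in[0,1]$,

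$$2^{\sum y}\le\prod(1+y)\le4(1+2\eta/N)^\tau\le4\exp(2\eta\tau/N).$$

So the small entries of these extensions sum to at most $2/\eta+3\tau/N$. Summing over $\eta=1,2,4,\dots$ gives at most $4+3/2$. Each half therefore has load at most $7.5$, and the returned choice has load at most $15$.

**Success probability.** Fix a choice with label $\lambda$ and load at most $1$. Let $a^*_g$ be the load of its option in group $g$.

We follow a sequence of stored records $D_0,D_1,\dots$, starting with the empty record. Given $D_{t-1}$, extend it by the fixed option of $g_t$ to obtain $D_t'$. If $\Phi(D_t')>4L$, stop. Otherwise let $D_t$ be the stored record with the signature of $D_t'$.

This record exists. Indeed, replacing a record by another with the same signature preserves its label and counters. By induction, the label of $D'_t$ is therefore that of the fixed choice on $g_1,\dots,g_t$, and its counters satisfy $c_j\le\sum_{s\le t}a^*_{g_s,j}\le1$. So $D'_t$ is not discarded. Moreover, $\Phi(D_t)\le\Phi(D_t')$.

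The record $D_{t-1}$ depends only on $g_1,\dots,g_{t-1}$. Conditioned on these, $g_t$ is uniform among more than $N/2$ groups, so $\mathbf E[a^*_{g_t,j}]\le2/N$. Hence $\mathbf E[y]\le2\eta/N$, and step 2 does not increase $\pi_j$ in expectation. Step 3 never increases $\sigma_j+\pi_j$.

It follows that $\Phi(D_t)$, frozen at the value $\Phi(D'_t)$ if we stop, is a nonnegative supermartingale with initial value $L$. By the maximal inequality (Appendix A.1), we stop with probability at most $1/4$. With probability at least $1/2$ we stop in neither half, and then the labels of the two final records sum to $\lambda$. ∎

We apply Lemma 13 twice, first to the cells within each district and then to the districts. Since $L=O(\log n)$, both applications take polynomial time. Together with Lemmas 11 and 12, this gives Theorem 1. The full algorithm and the proof are in Appendix A.4.

### 3.4 Concluding remarks

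**Many budgets are inherent.** Any constant approximation for our problem must solve a selection problem like that of Lemma 13. Suppose we want to choose $k$ out of $N$ vectors $a_g\in\{0,1\}^L$ so that each coordinate of their sum is at most a positive integer $\beta$.

Fix an integer $M\ge2$ and create $N$ stars that are very far apart. Star $g$ has a facility at its center and $a_{g,j}M^{2j}$ clients at distance $M^{-j}$, for each $j\in[L]$. Pad the stars to a common size $s=\sum_jM^{2j}$ with clients at distance zero. Let $m=ks$ and

$$f(x)=\max_{j\in[L]}\frac{\mathrm{Top}_{\ell_j}(x)}{\beta M^j},\qquad\ell_j=\min\{m,\beta M^{2j+1}\}.$$

A feasible choice has cost at most $3$. A choice in which some coordinate sums to $\xi\beta$ has cost at least $\min\{\xi,M\}$. With $M>3\alpha$, an $\alpha$-approximation thus finds a choice that exceeds $\beta$ by a factor of at most $3\alpha$. For constant $\alpha$, the instance has only $N\cdot2^{O(L)}$ clients.

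**Running time and randomness.** The running time is a polynomial of large degree, mostly because of the guesses, so we do not claim that the algorithm is practical. Randomness is used only for the order in Lemma 13. We leave open whether it can be removed, and whether the ratio can be made small.

## A Missing proofs

### A.1 A maximal inequality

Lemma 13 uses the following standard form of Ville's inequality.

**Theorem 14.** *If $Y_0,Y_1,\dots$ is a nonnegative supermartingale and $x>0$, then $\Pr[\sup_tY_t\ge x]\le\mathbf E[Y_0]/x$.*

### A.2 Proof of Lemma 8

The cells of levels $1,\dots,L$ inside $Q$ form a rooted tree. Cells of different levels count as different nodes, even when they are equal as sets. For each cell of level at least 2, call one of its largest children *heavy* and the other children *light*. The *leader* of a level-1 cell is an arbitrary client in it. The leader of a higher cell is the leader of its heavy child.

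For each legal sequence $e$, we add one set $X(e)$ to $\mathcal S(Q)$. At each level $i<L$, discard as many light cells as possible subject to their total size being at most $e_i$, taking the smallest first. Let $X(e)$ consist of the leader of $Q$ and the leaders of all light cells that were not discarded.

Given $X$, let $e$ be the legal rounding of $\mathrm{miss}(Q,X)$. We show that $X'=X(e)$ works.

**Size.** Let $n_i$ be the number of level-$i$ cells that meet $X$, so $n_L=1$ and $n_1\le|X|$. Fix $i<L$ and consider the following way of keeping light cells at level $i$. If a level-$(i+1)$ cell has $a\ge1$ children that meet $X$, keep its $a-1$ largest light children. If it has none, keep none.

In both cases, the light children that are not kept have total size at most that of the children avoiding $X$. For $a\ge1$, this is because the heavy child and the kept children are the $a$ largest children.

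This rule keeps $n_i-n_{i+1}$ light cells and discards total size at most $\mathrm{miss}_i(Q,X)\le e_i$. The construction of $X(e)$ keeps no more cells than that. Hence

$$|X(e)|\le1+\sum_{i<L}(n_i-n_{i+1})=n_1\le|X|.$$

**Missed clients.** Take a level-$i$ cell that avoids $X(e)$, and move to the parent as long as the current cell is heavy. The leader does not change along the way, and it is not in $X(e)$. So we end at a discarded light cell of some level $h\ge i$. Therefore

$$\mathrm{miss}_i(Q,X(e))\le\sum_{h=i}^Le_h\le2\sum_{h=i}^L\mathrm{miss}_h(Q,X).\qquad∎$$

### A.3 Proof of Lemma 9

We maintain a vector $x\in\mathbb Z^P$, initially zero. Each round builds one anchor system as follows. While unassigned clients remain, let $z$ be one with the largest value $x_z$, make it an anchor, and let $P_z$ be the set of unassigned clients within $7\Delta$ of $z$.

Define $g\in\mathbb Z^P$ by $g_z=|P_z|-1$ for anchors and $g_p=-1$ for all other clients. Then

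$$\langle g,x\rangle=\sum_{z\in Z}\sum_{p\in P_z}(x_z-x_p)\ge0,\qquad\|g\|_2^2=\sum_{z\in Z}|P_z|^2-|P|\le n^2.$$

The round ends by replacing $x$ with $x-g$. After $t$ rounds, we thus have $\|x\|_2^2\le tn^2$.

Suppose that each of the first $t$ systems has $\sum_{z\in Z\cap A}|P_z|\le m-1$. Then $\langle g,\mathbf 1_A\rangle\le-1$ in each of these rounds. By the Cauchy–Schwarz inequality,

$$t\le\langle x,\mathbf 1_A\rangle\le\sqrt n\cdot n\sqrt t.$$

Hence $t\le n^3$, and one of the first $n^3+1$ systems has the required property. ∎

### A.4 Proof of Theorem 1

The first set in the list takes one facility from each of the $k$ facility locations that have the most clients at distance zero, or from all locations if there are fewer than $k$. This set has cost zero whenever some solution does, which settles the case $\Delta=0$. The other sets come from Algorithm 3. Each call to Select in it is repeated independently $2n+|F|$ times, and any successful output is used.

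> **Algorithm 3:** The list of solutions
>
> Try every positive client–facility distance $\Delta$ for which at least $m$ clients are within $\Delta$ of $F$, every pair of legal sequences $b,\theta$ with positive entries, and every anchor system from Lemma 9. For each guess:
>
> 1. Work with the clients within $\Delta$ of $F$. Compute the hierarchy for $\theta$, the lists $\mathcal S(Q)$ and the districts.
> 2. For each anchor $z$, form one group for each cell $Q$ in its district. The group has a zero option and, for each $X\in\mathcal S(Q)$, an option with load $\mathrm{load}(Q,X)$ and label $(|X|,|Q|,0)$. Run Select for every legal budget $e$ and every target $(\kappa,\mu,0)$ with $\kappa,\mu\in[n]$.
> 3. Form one group for each anchor $z$. Each output of step 2 for $z$ is an option, with its actual load and label $(\kappa,\mu,|P_z|)$. Add two options of load zero: selecting nothing, with label $(0,0,0)$, and selecting only $z$, with label $(1,0,|P_z|)$.
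> 4. Run Select on these groups with budget $1710\,b$, for every admissible target in $\{0,\dots,n\}^3$. Each output is a plan. Move its centers to nearest facilities and add the resulting set to the list.

There are polynomially many guesses and calls, and each call takes polynomial time. Every set in the list has at most $k$ facilities, and it is nonempty because $\nu\ge m\ge1$.

Fix $S^*$ with $\Delta>0$. Consider the guess in which $\Delta$ and $b$ are as in Section 2, $\theta$ is as in Lemma 7, and the anchor system is as in Lemma 9. Take the plan of Lemma 11.

Consider a district in which this plan selects at least one cell, and let $a$ be the total load of the plan in that district. The vector $a$ is nonincreasing, with integer entries at most $2n$. Step 2 makes a call whose budget is the legal rounding of $a$ and whose target matches the plan in that district. If this call succeeds, its output has load at most $15\cdot2a=30a$. For every other district, one of the two extra options of step 3 reproduces the plan exactly.

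Suppose all these calls succeed. Then the groups of step 3 have a choice with the same admissible label as the plan and with load at most $30\cdot57\,b=1710\,b$. If the call of step 4 with this target also succeeds, it returns a plan with load at most $25650\,b$. By Lemmas 12 and 4, the resulting set $S$ satisfies

$$f(v(S))\le3\cdot25664\cdot2000^2\cdot f(v(S^*))\le10^{12}\cdot f(v(S^*))$$

for every monotone symmetric norm $f$.

We relied on at most $n+1$ calls. Given that the earlier ones succeeded, each fails with probability at most $2^{-2n-|F|}$ by Lemma 13. So the failure probability for $S^*$ is at most $2^{-n-|F|}$. A union bound over the at most $2^{|F|}$ sets $S^*$ proves the theorem. ∎
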